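\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\ve{\varepsilon}
\def\ph{\varphi}
\def\Tr{\operatorname{Tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\begin{center}
\textbf{A ONE--SIDED LITTLEWOOD INEQUALITY\\ AND CHOWLA'S COSINE PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it \small
We show that for every set $A$ of $n$ positive integers the sum $\sum_{a\in A}\cos at$ takes a value at most $-cn^{1/3}$, where $c>0$ is an absolute constant. The best exponent known before was $1/4$. In fact the negative part of the sum has $L^{3/2}$ norm at least $cn^{1/3}$, and this is sharp up to the value of $c$. The bound for the minimum extends to abelian groups with torsion, provided that only a small proportion of the frequencies have finite order, and there the exponent $1/3$ is best possible.}

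\section{Introduction}
\label{sec:intro}

Let $\T=\R/(2\pi\Z)$ carry the normalized Lebesgue measure. With a set $A$ of $n$ positive integers we associate the cosine sum
$$
    f_A(t)=\sum_{a\in A}\cos at \,,\qquad t\in\T \,.
$$
For a real function $f$ write $f_+=\max(f,0)$ and $f_-=\max(-f,0)$. The notation $X\ll Y$, or $Y\gg X$, means that $X\le CY$ with an absolute constant $C$.

Since $f_A$ has mean zero, $\|(f_A)_-\|_1=\frac12\|f_A\|_1$. Up to a constant factor this is the Wiener norm of the characteristic function of $A\cup(-A)$. Littlewood's conjecture, proved by Konyagin \cite{Kon} and by McGehee, Pigno and Smith \cite{MPS}, therefore gives the sharp estimate
\begin{equation}\label{f:Littlewood}
    \|(f_A)_-\|_1\gg\log n \,.
\end{equation}
Analogs of (\ref{f:Littlewood}) modulo a prime were studied by Green and Konyagin \cite{GK}, and by Konyagin and Shkredov \cite{KS}, who applied them to the Beurling--Helson theorem.

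The same question for the uniform norm is Chowla's cosine problem \cite{Ch52,Ch65}. It asks for the order of
$$
    K(n)=\inf_{|A|=n}\|(f_A)_-\|_\infty=\inf_{|A|=n}\Big(-\min_{t\in\T}f_A(t)\Big) \,.
$$
Difference sets of Sidon sets show that $K(n)\ll\sqrt n$, and Chowla conjectured that this is the true order. That $K(n)\to\infty$ was deduced in \cite{Uch} from Cohen's work \cite{Cohen} on Littlewood's conjecture. Roth \cite{Roth} obtained $K(n)\gg(\log n/\log\log n)^{1/2}$. The first bound going beyond (\ref{f:Littlewood}) is due to Bourgain \cite{Bou}, and Ruzsa \cite{Ruzsa} refined it to $\exp(c\sqrt{\log n})$. Polynomial bounds were found independently by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}, with exponent $1/10-o(1)$, and by Bedert \cite{Bedert}, whose final exponent is $1/5-o(1)$; see also \cite{Sh1,Yip}. The largest exponent so far is that of Shankar \cite{Sh2}.

\begin{theorem}
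\label{t:old}
    One has $K(n)\ge n^{1/4-o(1)}$ as $n\to\infty$.
\end{theorem}

Our main result raises the exponent to $1/3$, and does so in a much weaker norm.

\begin{theorem}
\label{t:main}
    There is an absolute constant $c>0$ such that every set $A$ of $n$ positive integers satisfies
\begin{equation}\label{f:main}
    \|(f_A)_-\|_{3/2}\ge c\,n^{1/3} \,.
\end{equation}
    In particular, $K(n)\ge c\,n^{1/3}$.
\end{theorem}

Inequality (\ref{f:main}) is sharp. More generally, for each fixed $1<p\le3/2$ it gives
\begin{equation}\label{f:all_p}
    \inf_{|A|=n}\|(f_A)_-\|_p\asymp n^{1-1/p} \,,
\end{equation}
with constants depending on $p$. Indeed, $(f_A)_-\le n$, so $\|(f_A)_-\|_p^p\ge n^{p-3/2}\|(f_A)_-\|_{3/2}^{3/2}\gg n^{p-1}$. In the other direction, for $A=\{1,\dots,n\}$ we have $|f_A(t)|\ll\min(n,1/|t|)$ on $[-\pi,\pi]$. Thus in this range, as in (\ref{f:Littlewood}), intervals are extremal up to a constant factor.

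Theorem \ref{t:main} does not reach the order conjectured by Chowla. It does, however, give the exact exponent for a slightly wider problem. In \S\ref{sec:torsion} we allow the frequencies to lie in the product of $\Z$ and a finite group. The bound $cn^{1/3}$ remains true if the proportion of frequencies of finite order is below an absolute constant (Theorem \ref{t:general}). For every fixed positive bound on this proportion, the exponent $1/3$ is attained even in the uniform norm (Theorem \ref{t:example}).

As in \cite{JMTZ} and \cite{Bedert}, we start from the fact that $2f_A$ is an idempotent for convolution. If it is almost nonnegative, then the projection onto functions with spectrum in $A\cup(-A)$ is almost a positive operator. In \S\ref{sec:lattice} we deduce that its range is almost closed under $f\mapsto|f|$, and that odd functions in the range almost vanish where $f_A$ is large. The idea that positivity excludes asymmetric structure appears, in a different form, in \cite{Bedert}. Our odd functions are the conjugate function $g$ of $(f_A)_+$ and the conjugate function of $|g|$. In \S\ref{sec:conjugate} we show by complex analysis that they cannot both be small where $f_A$ is large. These facts are combined in \S\ref{sec:proof}.

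\section{Almost positive projections}
\label{sec:lattice}

Let $G$ be a compact abelian group with normalized Haar measure, and let $\hat G$ be its dual group, written additively. As usual,
$$
    \hat f(\gamma)=\int_G f\,\overline{\gamma}\,,\qquad
    f*g(x)=\int_G f(y)g(x-y)\,dy\,,\qquad
    \langle f,g\rangle=\int_G f\,\overline g \,.
$$
A function is even if $f(-x)=f(x)$, and odd if $f(-x)=-f(x)$. Relations between measurable functions are understood almost everywhere.

Fix a finite set $S\subset\hat G$ with $S=-S$ and put
\begin{equation}\label{f:notation}
    \ph=\ph_S=\sum_{\gamma\in S}\gamma\,,\qquad M=\ph_+\,,\qquad \psi=\ph_- \,.
\end{equation}
These functions are real and even, $\ph=M-\psi$, and $\ph*\ph=\ph$. Convolution with $\ph$ is the orthogonal projection of $L^2(G)$ onto the functions with spectrum in $S$. We denote the distance from $f$ to this space by $\rho(f)$, so that
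\begin{equation}\label{f:rho}
    \rho(f)^2=\sum_{\gamma\notin S}|\hat f(\gamma)|^2=\|f\|_2^2-\langle\ph*f,f\rangle \,.
\end{equation}
Thus $\rho$ is a seminorm and $\rho(f)\le\|f\|_2$.

The range of a positive orthogonal projection is a sublattice (compare \cite{Douglas}). Our first lemma is a stable form of this fact. The computation is the one familiar from the theory of Dirichlet forms \cite{BD}.

\begin{lemma}
\label{l:modulus}
    For every real $f\in L^2(G)$,
$$
    \rho(|f|)^2\le\rho(f)^2+2\langle\psi*|f|,|f|\rangle \,.
$$
\end{lemma}

{\bf Proof.}
By (\ref{f:rho}),
$$
    \rho(|f|)^2-\rho(f)^2=\iint\big(-\ph(x-y)\big)\big(|f(x)f(y)|-f(x)f(y)\big)\,dx\,dy \,.
$$
The first factor is at most $\psi(x-y)$, and the second lies between $0$ and $2|f(x)f(y)|$.
$\hfill\Box$

\bigskip

If $\psi=0$, then $\ph$ is the density of the Haar measure of a subgroup, by the theorem of Kawada and It\^o \cite{KI}. A function with spectrum in $S$ is constant on this subgroup, so it vanishes there if it is odd. The next lemma is a stable form of this observation which does not require us to find a subgroup.

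\begin{lemma}
\label{l:odd}
    Let $v$ be a real odd measurable function with $|v|\le M$. Then
$$
    \|v\|_2^2\le2\rho(v)^2+4\langle\psi*M,M\rangle \,.
$$
\end{lemma}

{\bf Proof.}
Write $v=\theta M$, where $\theta$ is odd and $|\theta|\le1$. With $z=-x-y$, consider
$$
    I=\iint M(x)M(y)M(z)\big(\theta(x)+\theta(y)+\theta(z)\big)^2\,dx\,dy\ge0 \,.
$$
The Haar measure on $\{x+y+z=0\}$ is invariant under permutations of $x,y,z$. Since $M$ is even, each of the three squares contributes $\int\theta^2M\cdot(M*M)$ to $I$. Since $v$ is odd, each of the six mixed terms contributes
$$
    \iint v(x)v(y)M(x+y)\,dx\,dy=-\langle M*v,v\rangle \,.
$$
Therefore
\begin{equation}\label{f:triangle}
    2\langle M*v,v\rangle\le\int\theta^2M\cdot(M*M) \,.
\end{equation}

Put $E=\langle\psi*M,M\rangle$. From $M=\ph+\psi$ and $\ph*\ph=\ph$ we get
$$
    M*M=\ph+2\psi*M-\psi*\psi\le M+2\psi*M \,.
$$
So the right side of (\ref{f:triangle}) is at most $\|v\|_2^2+2E$. On the left side,
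$$
    \langle M*v,v\rangle=\langle\ph*v,v\rangle+\langle\psi*v,v\rangle\ge\|v\|_2^2-\rho(v)^2-E \,.
$$
Substituting both bounds in (\ref{f:triangle}) gives the lemma.
$\hfill\Box$

\section{On conjugate functions of nonnegative functions}
\label{sec:conjugate}

The conjugate function $\tilde f$ of $f\in L^2(\T)$ has Fourier coefficients $-i\operatorname{sgn}(k)\hat f(k)$, $k\in\Z$. Thus $\|\tilde f\|_2\le\|f\|_2$. If $f$ is real, then so is $\tilde f$, and $f+i\tilde f$ is the boundary value of a function in the Hardy space $H^2$ of the unit disc. For this and the other basic facts on Hardy spaces used below, see \cite{Zyg}.

We would like to know that a concentrated nonnegative function overlaps its conjugate. There is an obstacle. On the line, the Hilbert transform of $(1-t^2)^{-1/2}$, $|t|<1$, vanishes on $(-1,1)$, and this function only just fails to be square integrable. For this reason we conjugate twice.

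\begin{lemma}
\label{l:analytic}
    Let $M\in L^2(\T)$ be any nonnegative function, let $g=\tilde M$, and let $h$ be the conjugate function of $|g|$. Then
$$
    \|M\|_2^2\ll\|M\|_1^2+\|\min(M,|g|)\|_2^2+\|\min(M,|h|)\|_2^2 \,.
$$
\end{lemma}

{\bf Proof.}
We may assume that $\|M\|_1>0$. Let $U,V\in H^2$ have boundary values
$$
    U=M+ig\,,\qquad V=|g|+ih \,.
$$
Then $U(0)=\|M\|_1$. Inside the disc $\re U>0$. Also $\re V\ge|\im U|$ there, because $\re V$ and $\im U$ are the Poisson integrals of $|g|$ and $g$. Hence
\begin{equation}\label{f:denominator}
    |U+8V|\ge\re U+8|\im U|\ge|U| \,.
\end{equation}
It follows that
$$
    W=\frac{U}{U+8V}
$$
is analytic in the disc and $|W|\le1$. As $U\ne0$ almost everywhere on $\T$, both (\ref{f:denominator}) and the formula for $W$ remain valid almost everywhere on $\T$. The function $U^2W$ belongs to $H^1$, so
\begin{equation}\label{f:mean}
    \Big|\int_\T U^2W\Big|=|U(0)^2W(0)|\le\|M\|_1^2 \,.
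\end{equation}

Put $\mu=\min(M,|V|)$. We claim that almost everywhere on $\T$
\begin{equation}\label{f:pointwise}
    |U^2W-M^2|\le\tfrac14|U|^2+2^{14}\mu^2 \,.
\end{equation}

Case 1: $|g|\ge M$. Here $\mu=M$. Moreover $|U|\le\sqrt2\,|g|$, so $|W|\le1/4$ by (\ref{f:denominator}). This gives (\ref{f:pointwise}).

Case 2: $|g|<M\le64|V|$. Here $M\le64\mu$, and the left side of (\ref{f:pointwise}) is at most $|U|^2+M^2\le3M^2\le2^{14}\mu^2$.

Case 3: $64|V|<M$. By (\ref{f:denominator}), $|1-W|\le8|V|/M\le1/8$. Since $|g|\le|V|\le|U|/64$, we also have $|U^2-M^2|=|g|\,|U+M|\le|U|^2/32$. Again (\ref{f:pointwise}) follows.

Integrate (\ref{f:pointwise}), and use (\ref{f:mean}) together with $\|U\|_2^2\le2\|M\|_2^2$. We obtain
$$
    \|M\|_2^2\le\|M\|_1^2+\tfrac12\|M\|_2^2+2^{14}\|\mu\|_2^2 \,.
$$
It remains to note that $\mu\le\min(M,|g|)+\min(M,|h|)$.
$\hfill\Box$

\bigskip

To apply Lemma \ref{l:modulus} to conjugate functions we must control its error term. For $w\in L^1(\T)$ let $w^*(t)$ be the Hardy--Littlewood maximal function, that is, the supremum of the averages of $|w|$ over arcs containing $t$. We use the following case of the theorem of Hunt, Muckenhoupt and Wheeden \cite{HMW}. Its hypothesis is the condition $A_1$, which implies the condition $A_{3/2}$ of that paper.

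\begin{theorem}
\label{t:HMW}
    Let $w\in L^1(\T)$ be nonnegative, and suppose that $w^*\le Bw$ for a constant $B$. Then for all $f\in L^2(\T)$
$$
    \int_\T|\tilde f|^{3/2}w\le C(B)\int_\T|f|^{3/2}w \,,
$$
    where $C(B)$ depends only on $B$.
\end{theorem}

From now on $G=\T\times F$, where $F$ is a finite abelian group. For Theorem \ref{t:main} the reader may take $F=\{0\}$. The operations $f\mapsto\tilde f$ and $w\mapsto w^*$ act on functions on $G$ in the first variable.

We replace the function $\psi$ of (\ref{f:notation}) by a regular majorant, using the iteration of Rubio de Francia \cite{RdF}. By the maximal theorem there is an absolute constant $B$ with $\|w^*\|_{3/2}\le\frac B2\|w\|_{3/2}$ for all $w$. Put
$$
    \psi_0=\psi\,,\qquad\psi_{j+1}=\psi_j^*\,,\qquad D=\sum_{j\ge0}B^{-j}\psi_j \,.
$$
Then $D$ is even, and
\begin{equation}\label{f:D}
    D\ge\psi\,,\qquad\|D\|_{3/2}\le2\|\psi\|_{3/2}\,,\qquad D^*\le BD \,.
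\end{equation}
For nonnegative $u,v\in L^2(G)$ define
$$
    [u,v]=\langle D*u,v\rangle \,.
$$
This expression is symmetric, and it is additive and increasing in each argument. The next lemma says that the property of having a majorant $u$ with small $[u,u]$ survives conjugation, up to a small error in $L^2$.

\begin{lemma}
\label{l:majorant}
    Let $u\in L^2(G)$ be nonnegative, let $0<\delta\le1$, and suppose that $[u,u]\le\delta^4\|u\|_2^2$. Then for every real measurable $f$ with $|f|\le u$ there is a function $u'\ge u$ such that $\|u'\|_2\le2\|u\|_2$ and
$$
    [u',u']+\|(|\tilde f|-u')_+\|_2^2\ll\delta\|u\|_2^2 \,.
$$
\end{lemma}

{\bf Proof.}
Put $b=|\tilde f|$, so that $\|b\|_2\le\|u\|_2$. Take any nonnegative $v\in L^2(G)$ and let $w=D*v$. By (\ref{f:D}) we have $w^*\le D^**v\le Bw$. The Cauchy--Schwarz inequality then gives $(w^{1/2})^*\le B^{1/2}w^{1/2}$. Applying Theorem \ref{t:HMW} with the weight $w^{1/2}$ on each circle $\T\times\{y\}$, $y\in F$, we get
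\begin{equation}\label{f:weighted}
    \int b\min(b,D*v)\le\int b^{3/2}w^{1/2}\ll\int u^{3/2}w^{1/2}\le\|u\|_2\,[u,v]^{1/2} \,.
\end{equation}

Let $b_1$ equal $b$ where $b>D*u$, and zero elsewhere. With $v=u$, inequality (\ref{f:weighted}) becomes
\begin{equation}\label{f:first_cut}
    \|b-b_1\|_2^2+[u,b_1]\ll\delta^2\|u\|_2^2 \,.
\end{equation}
Let $b_2$ equal $b_1$ where $b>D*b_1$, and zero elsewhere. Using (\ref{f:weighted}) with $v=b_1$, and then (\ref{f:first_cut}), we find
\begin{equation}\label{f:second_cut}
    \|b_1-b_2\|_2^2+[b_1,b_2]=\int b_1\min(b,D*b_1)\ll\|u\|_2\,[u,b_1]^{1/2}\ll\delta\|u\|_2^2 \,.
\end{equation}
Take $u'=u+b_2$. Then $\|u'\|_2\le2\|u\|_2$ and $(b-u')_+\le b-b_2$. Since $b_2\le b_1$, we also have
$$
    [u',u']\le[u,u]+2[u,b_1]+[b_1,b_2] \,.
$$
The lemma now follows from (\ref{f:first_cut}) and (\ref{f:second_cut}).
$\hfill\Box$

\section{On the cosine problem in groups with torsion}
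\label{sec:torsion}

The dual group of $G=\T\times F$ is $\Z\times\hat F$. For $S\subset\Z\times\hat F$ let
$$
    S_0=S\cap(\{0\}\times\hat F)
$$
be the set of elements of $S$ of finite order. Any extension of Theorem \ref{t:main} has to take these elements into account, since $\ph_S\ge-1$ whenever $S\cup\{0\}$ is a finite subgroup. We prove the following statement in \S\ref{sec:proof}.

\begin{theorem}
\label{t:general}
    For every finite abelian group $F$ and every finite set $S\subset\Z\times\hat F$ with $S=-S$,
$$
    |S|\ll|S_0|+\|(\ph_S)_-\|_{3/2}^3 \,.
$$
\end{theorem}

In particular, $\min\ph_S\le-c|S|^{1/3}$ whenever $|S_0|/|S|$ is below a suitable absolute constant. The rest of this section shows that the exponent here is best possible.

\begin{theorem}
\label{t:example}
    For every $\ve>0$ there is a constant $C_\ve$ with the following property. There exist finite abelian groups $F$ and arbitrarily large finite sets $S\subset\Z\times\hat F$ with $S=-S$ and $0\notin S$ such that
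$$
    |S_0|\le\ve|S|\qquad\mbox{and}\qquad\min\ph_S\ge-C_\ve|S|^{1/3} \,.
$$
\end{theorem}

This says nothing about $K(n)$ itself. It does show that a proof of a larger exponent for $K(n)$, or of (\ref{f:all_p}) for some $p>3/2$, cannot tolerate any fixed proportion of frequencies of finite order.

The construction uses quadratic character sums of the kind familiar from two--weight codes \cite{CK}. Let $q$ be a power of two, let $\Tr:\F_q\to\F_2$ be the trace, and put $\chi(z)=(-1)^{\Tr z}$. We identify $\F_q^3$ with its dual by the pairing $\chi(x\cdot y)$.

\begin{lemma}
\label{l:signs}
    Let $r\ge1$, and let signs $\sigma_k=\pm1$, $k\in\F_2^r$, be given, with $\sigma_0=1$. If $q$ is sufficiently large in terms of $r$, then there is a map $s:\F_q^3\to\F_2^r$ with $s(0)=0$ for which the sums
$$
    \Sigma_k(y)=\sum_{x\in\F_q^3}(-1)^{k\cdot s(x)}\chi(x\cdot y)\,,\qquad y\in\F_q^3 \,,
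$$
    satisfy $\sigma_k\Sigma_k\ge-2q$ for all $k$, and $|\Sigma_k|\le q^2$ for all $k\ne0$.
\end{lemma}

{\bf Proof.}
For a nonempty set $T\subset\F_2^r\setminus\{0\}$ consider the polynomial
$$
    \sum_{k\in T}\ \prod_{l\in T\setminus\{k\}}(l\cdot X)\in\F_2[X_1,\dots,X_r] \,.
$$
It is nonzero, because for $k\in T$ all its summands but one are divisible by $k\cdot X$. The product of all these polynomials and of all the forms $k\cdot X$, $k\ne0$, has degree depending only on $r$. So for large $q$ it does not vanish at some $\beta\in\F_q^r$. This means that the elements $1/(k\cdot\beta)$, $k\ne0$, are defined and are linearly independent over $\F_2$.

We claim that the $\F_2$--linear map
$$
    \F_q^r\to\F_2^{\,2^r-1}\,,\qquad\alpha\mapsto\Big(\Tr\frac{k\cdot\alpha}{k\cdot\beta}\Big)_{k\ne0} \,,
$$
is onto. If not, the sum of its coordinates over some nonempty set $T$ vanishes identically. Then $\sum_{k\in T}k_i/(k\cdot\beta)=0$ for every $i$, which contradicts linear independence. We can therefore fix $\alpha$ such that $\chi\big((k\cdot\alpha)/(k\cdot\beta)\big)=\sigma_k$ for all $k\ne0$.

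Define the coordinates of $s$ by
$$
    s_i(a,b,c)=\Tr\Big(\frac{\beta_i^2ab}{c^2}+\frac{\alpha_ia+\beta_ib}{c}\Big)\quad(c\ne0)\,,\qquad s_i(a,b,0)=s_i(a,b,1) \,.
$$
Then $s(0)=0$, and $\Sigma_0\ge0$ by orthogonality. Let $k\ne0$, and put $\lambda=k\cdot\alpha$, $\nu=k\cdot\beta$ and $y=(\xi,\eta,\zeta)$. Since squaring is additive, the terms of $\Sigma_k(y)$ with a given $c\ne0$ add up to
$$
    \sum_{a,b}\chi\Big(\frac{\nu^2ab}{c^2}+\frac{\lambda a+\nu b}{c}+\xi a+\eta b+\zeta c\Big) \,.
$$
The sum over $a$ vanishes unless $b=(\lambda c+\xi c^2)/\nu^2$. Hence the displayed sum equals $q\chi(\lambda/\nu)\chi(L(c))=q\sigma_k\chi(L(c))$, where
$$
    L(c)=\frac{\xi c}{\nu}+\frac{\eta(\lambda c+\xi c^2)}{\nu^2}+\zeta c \,.
$$
The map $L$ is additive, so $\sum_{c\ne0}\chi(L(c))$ equals $q-1$ or $-1$. By the same computation with $c=1$, the terms with $c=0$ add up to $\pm q$. Thus $-2q\le\sigma_k\Sigma_k(y)\le q^2$.
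$\hfill\Box$

\bigskip

{\bf Proof of Theorem \ref{t:example}.}
In $\F_2^4$ take the sets
$$
    Y_0=\{v:\ v_1v_2+v_3v_4=1\}\,,\qquad Y_1=Y_{-1}=\{0\} \,,
$$
and for $k\in\F_2^4$ put
$$
    P_k(t)=\frac1{16}\sum_{j=-1}^{1}e^{ijt}\sum_{v\in Y_j}(-1)^{k\cdot v} \,.
$$
We have $|Y_0|=6$, and $\sum_v(-1)^{v_1v_2+v_3v_4+k\cdot v}=\pm4$ for every $k$. Consequently
$$
    P_0(t)=\frac{6+2\cos t}{16}\,,\qquad P_k(t)=\frac{\pm2+2\cos t}{16}\quad(k\ne0) \,.
$$
So there are signs $\tau_k$, with $\tau_0=1$, such that $0\le\tau_kP_k\le1/2$ everywhere.

Fix $m\ge1$ with $(3/4)^m<\ve$, and split each vector $k\in\F_2^{4m}$ into blocks $k^{(1)},\dots,k^{(m)}\in\F_2^4$. Apply Lemma \ref{l:signs} with $r=4m$ and $\sigma_k=\prod_{l}\tau_{k^{(l)}}$. Let $S\subset\Z\times\F_q^3$ consist of all pairs
$$
    \Big(\sum_{l=1}^mj_l3^l,\ x\Big)\,,\qquad\mbox{where }\ j_l\in\{-1,0,1\}\ \mbox{ and }\ s(x)^{(l)}\in Y_{j_l}\ \mbox{ for all }l \,.
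$$
Different vectors $(j_1,\dots,j_m)$ give different integers. We have $S=-S$ because $Y_{-j}=Y_j$ and $-x=x$. Also $0\notin S$, because $s(0)=0$ and $0\notin Y_0$.

Expanding the characteristic functions of the sets $Y_j$ in characters of $\F_2^4$, we obtain
$$
    \ph_S(t,y)=\sum_{k\in\F_2^{4m}}\Big(\prod_{l=1}^m\tau_{k^{(l)}}P_{k^{(l)}}(3^lt)\Big)\,\sigma_k\Sigma_k(y)\ge-16^m\cdot2^{-m}\cdot2q \,.
$$
Since $|\Sigma_k(0)|\le q^2$ for $k\ne0$, the map $s$ takes each value $16^{-m}q^3+O(q^2)$ times. Therefore, as $q\to\infty$,
$$
    |S|\sim(8/16)^mq^3\,,\qquad|S_0|\sim(6/16)^mq^3 \,.
$$
For all large $q$ the set $S$ has the required properties.
$\hfill\Box$

\section{Proof of Theorem \ref{t:main}}
\label{sec:proof}

Theorem \ref{t:main} is the case $F=\{0\}$, $S=A\cup(-A)$ of Theorem \ref{t:general}, since then $S_0$ is empty and $\ph_S=2f_A$. So it is enough to prove the latter.

\bigskip

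{\bf Proof of Theorem \ref{t:general}.}
We use the notation (\ref{f:notation}) and put $N=|S|$. If the theorem is false, there is a sequence of groups $F$ and nonempty sets $S$ along which
\begin{equation}\label{f:contrary}
    |S_0|=o(N)\,,\qquad\|\psi\|_{3/2}=o(N^{1/3}) \,.
\end{equation}
All functions below depend on the member of this sequence, and $o(\cdot)$ refers to the limit along it. Let $g=\tilde M$, and let $h$ be the conjugate function of $|g|$. Conjugation is given by an odd multiplier, so it takes even functions on $G$ to odd ones. Hence $g$ and $h$ are odd.

We first construct a common majorant for $\ph$, $g$ and $h$. Put $u_0=|\ph|=\ph+2\psi$, so that $\|u_0\|_2^2=N$. By the Hausdorff--Young inequality, (\ref{f:D}) and (\ref{f:contrary}),
\begin{equation}\label{f:HY}
    \|\hat\psi\|_3=o(N^{1/3})\,,\qquad\|\hat D\|_3=o(N^{1/3}) \,.
\end{equation}
Since $\|\hat\ph\|_3=N^{1/3}$, we get $\|\hat u_0\|_3=O(N^{1/3})$. H\"older's inequality now gives
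$$
    [u_0,u_0]=\sum_\gamma\hat D(\gamma)|\hat u_0(\gamma)|^2\le\|\hat D\|_3\|\hat u_0\|_3^2=o(N) \,.
$$
Apply Lemma \ref{l:majorant} to $u_0$ and $f=M$, with $\delta=o(1)$. It gives $u_1\ge u_0$ with
$$
    N\le\|u_1\|_2^2\le4N\,,\qquad[u_1,u_1]=o(N)\,,\qquad\|(|g|-u_1)_+\|_2=o(\sqrt N) \,.
$$
Apply the lemma again, to $u_1$ and $f=\min(|g|,u_1)$. For this $f$ we have $\|h-\tilde f\|_2\le\|(|g|-u_1)_+\|_2=o(\sqrt N)$. We thus obtain a function $u\ge u_1\ge|\ph|$ such that
\begin{equation}\label{f:u}
    [u,u]=o(N)\,,\qquad\|(|g|-u)_+\|_2+\|(|h|-u)_+\|_2=o(\sqrt N) \,.
\end{equation}

Call a sequence of real functions $f\in L^2(G)$ {\it admissible} if, for some constant $C$ independent of the member of the sequence,
\begin{equation}\label{f:admissible}
    \rho(f)=o(\sqrt N)\qquad\mbox{and}\qquad\|(|f|-Cu)_+\|_2=o(\sqrt N) \,.
\end{equation}
Admissible sequences form a real vector space, and $\ph$ is admissible.

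We claim that $|f|$ is admissible whenever $f$ is. Only the first condition in (\ref{f:admissible}) needs checking. Let $f'=\max(-Cu,\min(f,Cu))$. Then $\|f-f'\|_2=o(\sqrt N)$, and hence $\rho(f')=o(\sqrt N)$. Since $\psi\le D$ and $|f'|\le Cu$, Lemma \ref{l:modulus} and (\ref{f:u}) give
$$
    \rho(|f'|)^2\le\rho(f')^2+2C^2[u,u]=o(N) \,.
$$
As $\rho(|f|)\le\rho(|f'|)+\|f-f'\|_2$, the claim follows.

In particular, $M=(|\ph|+\ph)/2$ and $\psi=(|\ph|-\ph)/2$ are admissible. By (\ref{f:rho}), conjugation does not increase $\rho$. Together with (\ref{f:u}) and the claim, this shows in turn that $g$, $|g|$ and $h$ are admissible.

Now let $f$ be either $g$ or $h$, and put
$$
    v=\tfrac12\big(|f+M|-|f-M|\big) \,.
$$
This function is admissible and odd, and $|v|=\min(M,|f|)$. Moreover $\langle\psi*M,M\rangle\le[u,u]=o(N)$. So Lemma \ref{l:odd} gives
\begin{equation}\label{f:no_overlap}
    \|\min(M,|g|)\|_2^2+\|\min(M,|h|)\|_2^2=o(N) \,.
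\end{equation}

Next, by the admissibility of $\psi$, H\"older's inequality and (\ref{f:HY}),
\begin{equation}\label{f:psi_small}
    \|\psi\|_2^2=\rho(\psi)^2+\sum_{\gamma\in S}|\hat\psi(\gamma)|^2\le\rho(\psi)^2+N^{1/3}\|\hat\psi\|_3^2=o(N) \,.
\end{equation}
For $y\in F$ let $M_0(y)$ be the mean of $M$ over the circle $\T\times\{y\}$. Taking this mean is the orthogonal projection onto the functions with spectrum in $\{0\}\times\hat F$. Since $M=\ph+\psi$, relations (\ref{f:contrary}) and (\ref{f:psi_small}) yield
\begin{equation}\label{f:M_0}
    \|M_0\|_2\le|S_0|^{1/2}+\|\psi\|_2=o(\sqrt N) \,.
\end{equation}

Finally, apply Lemma \ref{l:analytic} on each circle $\T\times\{y\}$ and average over $y\in F$. By (\ref{f:no_overlap}) and (\ref{f:M_0}),
$$
    \|M\|_2^2\ll\|M_0\|_2^2+\|\min(M,|g|)\|_2^2+\|\min(M,|h|)\|_2^2=o(N) \,.
$$
Adding (\ref{f:psi_small}), we arrive at $N=\|\ph\|_2^2=\|M\|_2^2+\|\psi\|_2^2=o(N)$, a contradiction.
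$\hfill\Box$

\bigskip

{\bf Remark.}
The bound $K(n)\gg n^{1/3}$ alone requires no weighted inequalities. If one assumes $\|\psi\|_\infty=o(N^{1/3})$ in (\ref{f:contrary}), then $D$ may be taken to be the constant $\|\psi\|_\infty$. The weights in the proof of Lemma \ref{l:majorant} are then constant, and Theorem \ref{t:HMW} reduces to the theorem of M.~Riesz that conjugation is bounded on $L^{3/2}(\T)$. The rest of the argument is unchanged.

\end{document}
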